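\documentclass[oneside,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
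\DeclareMathOperator{\CH}{CH}

\title{A Whitney theorem for injective morphisms over $\Fp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every irreducible projective variety of dimension $n\geq 3$ over $\Fp$, with arbitrary singularities, admits an injective morphism to $\P^{2n}$. The morphism can be given by a $p$-power of any prescribed ample line bundle. This answers Görlach's algebraic Whitney question over $\Fp$ in these dimensions. The bound $2n$ is optimal, and the statement is false over every uncountable algebraically closed field. As a consequence, irreducible affine varieties of dimension $n\geq3$ over $\Fp$ inject into $\A^{2n}$, and the universal bound for the number of separating invariants over this field drops from $2n+1$ to $2n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

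Whitney's two embedding theorems rest on different ideas. General position places an $n$-manifold in $\mathbb R^{2n+1}$. To reach $\mathbb R^{2n}$, one has to cancel the finitely many double points of a general map. The first step has a classical algebraic counterpart, since a general projection maps any $n$-dimensional projective variety injectively to $\P^{2n+1}$. Görlach \cite[Question~1.1]{Gor19} asked for a counterpart of the second.

\begin{question}\label{qu}
Can every projective variety of dimension $n$ be mapped injectively to $\P^{2n}$?
\end{question}

He posed the question for connected complex varieties. A variety with two disjoint components of dimension $n$ is ruled out by \cite[Lemma~3.1]{Gor19}, so we take all varieties to be irreducible. We show that the answer depends on the ground field.
\begin{itemize}
\item Over $\Fp$, the answer is yes for every variety of dimension $n\geq3$ and every prime $p$. This is our main result, Theorem~\ref{thm:main}.
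\item Over an uncountable algebraically closed field, such as $\mathbb C$, zero-cycles provide an obstruction, and there are simple counterexamples for all $n\geq2$. See Example~\ref{ex:uncountable}.
\end{itemize}

Following \cite{Gor19}, let the \textbf{injection dimension} $\gamma(X)$ be the least $s$ for which there is an injective morphism $X\to\P^s$. Let $\gamma(X,L)$ be the least such $s$ among morphisms given by sections of a line bundle $L$.

For curves, the subject goes back to work on cuspidal projections by Ferrand \cite{Fer79}, in positive characteristic, and by Piene \cite{Pie81}. Ballico and Ventura \cite{BV18} study Question~\ref{qu} for curves over any algebraically closed field, and attribute that case to Micha\l ek. In higher dimension, Dufresne and Jeffries \cite{DJ16} investigated toric varieties and conjectured the bound $2n$ for Segre--Veronese varieties. Injections into $\P^{2n}$ have been constructed for Veronese varieties \cite{Duf08} and for certain products of projective spaces and weighted projective spaces \cite[\S4]{Gor19}. These constructions use explicit coordinates. To our knowledge, the best bound available for arbitrary varieties has remained $2n+1$ over every algebraically closed field.

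\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro}
Let $X$ be a projective variety of dimension $n\geq3$ over $\Fp$, and let $L$ be an ample line bundle on $X$. Then $\gamma(X,L^{p^e})\leq 2n$ for all $e\gg0$.
\end{thm}

The lower bounds coming from connectedness theorems, in particular \cite[Theorem~1.2]{Gor19}, thus become equalities.

\begin{thm}[Corollary~\ref{cor:exact}]
Let $X$ and $L$ be as above, and let $m\geq2$ be prime to $p$. Then $\gamma(X,L^{mp^e})=2n$ for all $e\gg0$. If $X$ has an irreducible finite étale cover of degree at least two, then $\gamma(X)=2n$.
\end{thm}

For example, an abelian variety of dimension $n\geq3$ over $\Fp$ has injection dimension exactly $2n$, although Van de Ven's Chern class computation \cite{VdV75} excludes an embedding in $\P^{2n}$. One coordinate of our morphism can be prescribed, which gives an affine version. It improves the bound $2n+1$ for separating invariants \cite[Proposition~5.1.1]{Duf08}, and applies in particular to modular representations of finite groups.

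\begin{thm}[Corollary~\ref{cor:affine}]
Every affine variety of dimension $n\geq3$ over $\Fp$ admits a finite injective morphism to $\A^{2n}$. If a group acts on an affine variety over $\Fp$ and the invariant ring has transcendence degree $n\geq3$, then there is a separating set of at most $2n$ invariants.
\end{thm}

The proof of Theorem~\ref{thm:intro} has two parts. In Section~\ref{sec:diag} we show that it suffices to cut out the diagonal of the cone over $X$ by $2n+1$ \emph{antisymmetric} equations of $p$-power degree. This is modelled on the deleted product criteria of topology \cite{Hae63}. The use of Frobenius powers to modify a projection follows Cowsik--Nori \cite{CN78}, Ferrand \cite{Fer79} and Kedlaya \cite{Ked05}. In Section~\ref{sec:constr} we construct the equations. General ones have finitely many unwanted zeros, and we cancel these along curves. On affine varieties, such cancellation is the content of the splitting theorems of Mohan Kumar--Murthy--Roy and Murthy \cite{MMR88,Mur94}, and of the addition and subtraction principles of Bhatwadekar--Sridharan \cite{BS00}. We prove a projective version, Theorem~\ref{thm:equations}, in which the main difficulty is to prevent new zeros from appearing at infinity.

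Our morphisms are in general inseparable. The hypothesis $n\geq3$ is needed to avoid triple points, and the method does not decide the cases $n=1,2$ over $\Fp$.

\section{Injections and equations for the diagonal}\label{sec:diag}

A list of functions is injective when their differences $f(v)-f(w)$ cut out the diagonal. After fixing notation, we show that arbitrary antisymmetric equations can be exchanged for such differences, one at a time.

\subsection{Conventions and standard facts}

Except in Example~\ref{ex:uncountable}, the ground field is $k=\Fp$. Varieties are reduced and irreducible, and points are closed. The letters $q,q',q_0,q_1$ always denote powers of $p$. For an ideal $I$, we write $I^{[q]}$ for the ideal generated by the $q$-th powers of its elements. A \textbf{form} is a homogeneous element of a graded ring. Besides Bertini's theorems \cite[Théorème~6.3]{Jou83}, we use three standard facts.

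\begin{itemize}
\item[(F1)] On a projective variety $Y$, the zero set of fewer than $\dim Y$ forms is connected \cite{FH79}, \cite[Théorème~7.1]{Jou83}.
\item[(F2)] Let $Z\to Z'$ be a finite morphism of reduced affine $k$-schemes of finite type. If $b\in\O(Z)$ is constant on the fibres, then some $b^q$ is pulled back from $Z'$. Indeed, adjoining $b$ to the coordinate ring of the image gives a finite universal homeomorphism, and this factors a power of Frobenius \cite[Proposition~6.6]{Kol97}.
\item[(F3)] Every point of an algebraic group over $k$ has finite order. In particular, a line bundle of degree zero on each component of a reduced projective curve is torsion.
\end{itemize}

We also use the usual dimension count. Suppose that the points of a constructible set $P$ impose affine-linear conditions, varying algebraically, on a finite-dimensional space of parameters, and that each solution set is empty or has codimension at least $c$. Then, for a general parameter, the conditions hold only on a subset of $P$ of dimension at most $\dim P-c$. Our subsets will be stable under scaling and will not contain the origin, so they are empty as soon as their dimension is at most zero.

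\begin{lemma}\label{lem:immersion}
Let $Q$ be a finitely generated graded domain with $Q_0=k$. Let $\Delta\subsetneq\Proj Q$ be the zero set of some forms of degree one, and let $U$ be its complement. Then $H:=\O(1)|_U$ is invertible, $\O(d)|_U=H^d$, and for $d\gg0$ the forms of degree $d$ vanishing on $\Delta$ define an immersion of $U$.
\end{lemma}

\begin{proof}
Each of the given linear forms $t$ trivializes $\O(1)$ on $\{t\neq0\}$. This open set is embedded by $t^d$ and the forms $gt^{d-\deg g}$, where $g$ runs through homogeneous generators of $Q$.
\end{proof}

For the rest of this section, $X\subseteq\P^r$ is a projective variety of dimension $n$, with homogeneous coordinate ring $R$ and cone $\hat X=\Spec R$. Let $\hat\Delta\subseteq\hat X^2$ be the diagonal. Put $\delta f(v,w):=f(v)-f(w)$ and
\[
S:=\{a\in R\otimes R \mid a(-w,-v)=a(v,w)\},
\]
graded by total degree. Since $(-1)^q=-1$ in $k$, the elements of $S_q$ are antisymmetric, those of $S_{q-1}$ are symmetric, and $\delta R_q\subseteq S_q$. This holds also for $p=2$. The variety $\Proj S$ is the quotient of $\Proj(R\otimes R)$ by the exchange of factors. The image of $\hat\Delta$ in it is the zero set of $\delta R_1$, so Lemma~\ref{lem:immersion} applies.

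\begin{lemma}\label{lem:cone}
Let $f_0,\dots,f_s\in R$ be forms of $p$-power degrees with $V(\delta f_0,\dots,\delta f_s)=\hat\Delta$. Raised to any common $p$-power degree, they define an injective morphism $X\to\P^s$.
\end{lemma}

\begin{proof}
As $\delta(f^q)=(\delta f)^q$, we may assume that the degrees agree. The map $f\colon\hat X\to\A^{s+1}$ is injective, so it vanishes only at the origin. If $f(v)$ is a multiple of $f(w)$, then $f(v)=f(\lambda w)$ for some $\lambda\in k$, and hence $v=\lambda w$.
\end{proof}

\subsection{Exchanging antisymmetric equations for differences}

\begin{definition}
A \textbf{matching} is a closed subset $Z\subseteq\hat X^2\setminus\hat\Delta$ of dimension at most $2$, stable under scaling and under exchange of factors, such that $\pr_1|_Z$ is injective and every pair in $Z$ is linearly independent.
\end{definition}

Given a matching, write $u\approx v$ if $u=v$ or $(u,v)\in Z$. This is an equivalence relation compatible with scaling. It matches each line through the origin of $\hat X$ with at most one other line.

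\begin{lemma}\label{lem:interpolation}
Let $Z$ be a matching and let $a\in S_{q_0}$ vanish on $\hat\Delta$. Let $u_1,\dots,u_t\in\hat X\setminus\{0\}$ span distinct lines, no two of which are matched, and let $c_1,\dots,c_t\in k$. Then for some $q$ there is $f\in R_{qq_0}$ with $\delta f=a^q$ on $Z$ and $f(u_i)=c_i^q$ for all $i$.
\end{lemma}

\begin{proof}
The cone $\overline Z\cap\hat\Delta$ has dimension at most one. Choose a non-empty finite union of lines $F\subseteq\hat X$ that is closed under $\approx$ and contains the $u_i$ and $\pr_1(\overline Z\cap\hat\Delta)$. Forms of large degree can be prescribed independently on these lines. After raising $a$ and the $c_i$ to a $p$-power, we therefore find a form $f'$ of the same degree as $a$ such that $f'(u_i)=c_i$ and $a':=a-\delta f'$ vanishes on $Z\cap\pr_1^{-1}(F)$. Here, for two matched lines, we prescribe $f'$ on one of them and let the required difference determine it on the other.

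The form $a'$ vanishes on $\hat\Delta$. By the Nullstellensatz in $S$, for large $q$ we have $(a')^q=\sum_i a'r_i\,\delta x_i$ with $x_i\in R_1$ and forms $r_i\in S$. The degree of $a'r_i$ is one less than a power of $p$, so $a'r_i$ is symmetric. Hence
\[
b(v,w):=\sum_i (a'r_i)(v,w)\,x_i(v)\qquad\text{satisfies}\qquad b(v,w)-b(w,v)=a'(v,w)^q .
\]
The closed cone $Z^+:=Z\cup\{(v,v)\mid v\in F\}$ meets $\{0\}\times\hat X$ only in the origin, so $\pr_1\colon Z^+\to\hat X$ is finite. The function $b$ vanishes on the fibres over $F$, because $a'$ does. Every other fibre has at most one point. By (F2), we have $b^{q'}=f''\circ\pr_1$ on $Z^+$ for some $q'$ and some $f''\in R$, which we may take homogeneous. Then $f''|_F=0$ and $\delta f''=(a')^{qq'}$ on $Z$. The form $f:=(f')^{qq'}+f''$ has the required properties.
\end{proof}

\begin{thm}\label{thm:exchange}
Let $n\geq3$ and $0\neq f_0\in R_1$. Suppose that $\hat\Delta=V(\delta f_0,a_1,\dots,a_{2n})$ for forms $a_i\in S$ of $p$-power degrees. Then $\hat\Delta=V(\delta f_0,\delta f_1,\dots,\delta f_{2n})$ for some forms $f_i\in R$ of $p$-power degrees.
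\end{thm}

\begin{proof}
Given $f_0,\dots,f_j$, let $O_j\subseteq\hat X\setminus\{0\}$ be their zero set. Let $D_j\subseteq\hat X^2$ and $T_j\subseteq\hat X^3$ be the sets of pairs and triples of pairwise distinct points lying in one fibre of $(f_0,\dots,f_j)$. We construct the $f_j$ inductively, changing the remaining $a_i$ as we go, so that all degrees are powers of $p$,
\[
\hat\Delta=V(\delta f_0,\dots,\delta f_j,a_{j+1},\dots,a_{2n}),
\]
and
\begin{equation}\label{eq:dims}
\dim O_j\leq n-j,\qquad \dim D_j\leq 2n+1-j,\qquad \dim T_j\leq 3n+1-2j .
\end{equation}
For $j=0$ these bounds hold because all fibres of $f_0$ have dimension $n$. Now let $j<2n$. Since $f_i(\lambda x)-f_i(\mu x)=(\lambda-\mu)^{\deg f_i}f_i(x)$, we have:
\begin{equation}\label{eq:line}
\text{a linearly dependent pair in $D_j$ lies on a line contained in $O_j\cup\{0\}$.}
\end{equation}

\emph{Step 1: producing a matching.} Put $a:=a_{j+1}$ and $c:=2n-1-j$. Replace each of the $c$ forms $a_i$ with $i\geq j+2$ by $a_i^q+ar_i$, where $q$ is large and the $r_i\in S$ are general forms of the appropriate degrees. The zero set of the whole system does not change. Let
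\[
Z:=D_j\cap V(a_{j+2},\dots,a_{2n}).
\]
Whatever the $r_i$ are, $a$ has no zero on $Z$. By Lemma~\ref{lem:immersion}, a point of $D_j$ with $a\neq0$ imposes $c$ independent conditions on the $r_i$. Hence $\dim Z\leq 2n+1-j-c=2$.

By \eqref{eq:line}, the linearly dependent pairs in $D_j$ form a set of dimension at most $n-j+1$. As $n-j+1-c=2-n\leq 0$, none of them lies in $Z$.

Finally, let $(u,v,w)\in T_j$ be such that $(u,v)$ and $(u,w)$ are both linearly independent. Then $(u,w)$ is a multiple of neither $(u,v)$ nor $(v,u)$, so the two pairs define different points of $\Proj S$. Requiring both to lie in $Z$ is therefore impossible or imposes $2c$ independent conditions. Since
\[
3n+1-2j-2c=3-n\leq0,
\]
no such triple occurs for general $r_i$. Thus $\pr_1|_Z$ is injective, and $Z$ is a matching.

\emph{Step 2: replacing $a$.} Lemma~\ref{lem:interpolation} gives a form $f$ of $p$-power degree such that $\delta f$ agrees on $Z$ with a power of $a$. Let $M_q$ be the space of forms $h$ of degree $q\deg f$ with $\delta h|_Z=0$. For every $h\in M_q$, the form $f_{j+1}:=f^q+h$ has $\delta f_{j+1}\neq0$ everywhere on $Z$, so $\delta f_{j+1}$ can replace $a$. It remains to obtain \eqref{eq:dims} for $j+1$.

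Call a triple \emph{special} if it lies in one line or in the union of two matched lines. We claim that for large $q$ the following linear maps on $M_q$ are all surjective:
\begin{enumerate}
\item $h\mapsto h(u)$, for $u\neq0$;
\item $h\mapsto h(u)-h(v)$, for $u\not\approx v$;
\item $h\mapsto(h(u)-h(v),\,h(u)-h(w))$, for non-special triples of pairwise inequivalent points.
\end{enumerate}
Fix the points first. Choose $u_1,\dots,u_t$ as in Lemma~\ref{lem:interpolation} such that each of our points is equivalent to a multiple of some $u_i$. By that lemma with $a=0$, the functionals $h\mapsto h(u_i)$ are linearly independent for large $q$. If $u\approx\lambda u_i$, then $h(u)=\lambda^{\deg h}h(u_i)$, and $\lambda\mapsto\lambda^{\deg h}$ is injective. So evaluations at inequivalent points are distinct points on the coordinate axes of $k^t$. This gives (1) and (2). Three distinct points on the axes are collinear only if they lie on a single axis, which gives (3). Surjectivity is an open condition on the points, and it persists as $q$ grows because $h^p\in M_{pq}$ for $h\in M_q$. By Noetherianity one $q$ works for all points, proving the claim.

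Take $h\in M_q$ general. A pair or triple that contains two distinct equivalent points does not lie in a fibre of $f_{j+1}$. The dimension count therefore gives \eqref{eq:dims} for $j+1$, except possibly for the special triples in $T_j$. Two points of a special triple lie on one line, and this line lies in $O_j\cup\{0\}$ by \eqref{eq:line}. It determines its partner, if it has one. So special triples occur only for $j\leq n-1$, and they form a set of dimension at most $(n-j-1)+3$. This is at most $3n+1-2(j+1)$, because $j\leq n-1\leq 2n-3$.
\end{proof}

\section{Obstructions}

Before constructing the equations required by Theorem~\ref{thm:exchange}, we explain why the target dimension cannot be lowered and why the ground field matters.

\subsection{Connectedness}

The first part of the next statement is \cite[Theorem~1.2]{Gor19}. We recall its proof to show that it applies in characteristic $p$.

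\begin{prop}\label{prop:lower}
Let $X$ be a projective variety of dimension $n$.
\begin{enumerate}
\item If $m\geq2$ is prime to $p$, then $\gamma(X,L^m)\geq2n$ for every line bundle $L$.
\item If $X$ has an irreducible finite étale cover $X'$ of degree at least two, then $\gamma(X)\geq2n$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $f_0,\dots,f_s\in H^0(X,L^m)$ define an injection. Then $L$ is ample. Let $R$ be its section ring. In the variety $\Proj(R\otimes R)$, of dimension $2n+1$, the $\delta f_i$ cut out the disjoint union of the $m$ sets $\{w=\xi v\}$ with $\xi^m=1$. By (F1), $s+1\geq2n+1$.

(2) Given an injection $X\to\P^s$, the preimage of the diagonal under the finite morphism $X'\times X'\to\P^s\times\P^s$ is $X'\times_XX'$, which is disconnected. By the Fulton--Hansen theorem \cite{FH79}, this preimage would be connected if $2n>s$.
\end{proof}

\begin{ex}\label{ex:affine}
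Let $X$ be $\A^n$ with two points $v\neq w$ identified. If $f_1,\dots,f_s$ inject $X$ into $\A^s$, then $(v,w)$ is an isolated zero of the $s$ functions $\delta f_i$ on $\A^{2n}$. Hence $s\geq2n$.
\end{ex}

\subsection{Zero-cycles over larger fields}

Zero-cycles are known to obstruct embeddings of affine varieties \cite{BMS89}. They also obstruct injections.

\begin{ex}\label{ex:uncountable}
Work over an uncountable algebraically closed field of any characteristic. Let $A$ be the $n$-th power of a non-supersingular elliptic curve, with $n\geq2$. Its $\ell$-adic cohomology $H^2(A)$ is not spanned by divisor classes. There is a point $a\in A$ with
\[
[a]+[-a]\neq2[0]\quad\text{in }\CH_0(A)_{\mathbb Q}.
\]
Otherwise, by the argument of Bloch and Srinivas \cite{BS83}, a multiple of the correspondence $\Gamma_{\mathrm{id}}+\Gamma_{-\mathrm{id}}-2(A\times0)$ would be rationally equivalent to a cycle on $D\times A$ for a divisor $D$. This correspondence acts on $H^2(A)$ as multiplication by $2$, so the components of $D$ would span $H^2(A)$.

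Let $X$ be the projective variety obtained from $A$ by identifying $0$ and $a$. We claim that $\gamma(X)=2n+1$. Suppose that $X$ injects into $\P^{2n}$, and let $f\colon A\to\P^{2n}$ be the induced morphism. The ample bundle $L=f^*\O(1)$ is a translate of a symmetric one, so $c_1(L)^n=d[c]$ in $\CH_0(A)_{\mathbb Q}$ for some point $c$ \cite{Bea86,DM91}. The class of the diagonal of $\P^{2n}$ therefore pulls back under $f\times f$ to $d^2[(c,c)]$.

The preimage of that diagonal consists of the diagonal of $A$ and the isolated points $(a,0)$ and $(0,a)$. These two points have the same positive intersection multiplicity $\mu$. Pushing forward by subtraction $A\times A\to A$ shows that $\mu([a]+[-a])$ is a multiple of $[0]$. Comparing degrees contradicts the choice of $a$.
\end{ex}

\section{Construction of injections}\label{sec:constr}

We first prove a general result on defining equations, and then apply it to a symmetric square. Until Subsection~\ref{ssec:sym}, let $Q$, $\Delta$, $U$ and $H$ be as in Lemma~\ref{lem:immersion}, with $\Delta\neq\emptyset$. Put $Y:=\Proj Q$ and assume $N:=\dim Y\geq2$. We write $Z_0(U_{\sm})$ for the group of zero-cycles on the smooth locus, and identify finite sets with reduced cycles.

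\begin{definition}
A \textbf{curve} is a one-dimensional closed subvariety $C\subseteq U$ that is affine and meets $U_{\sm}$. Put $C^\circ:=C_{\sm}\cap U_{\sm}$. Let $\Rat(U)\subseteq Z_0(U_{\sm})$ be generated by the cycles $\dv_C\phi$, where $C$ is a curve and $\phi\in k(C)^*$ takes the value $1$ at all points of the normalization of $C$ above $C\setminus C^\circ$.
\end{definition}

\begin{thm}\label{thm:equations}
Suppose that $\Rat(U)$ contains every point of a dense open subset of $U_{\sm}$. Then $\Delta$ is the zero set of $N$ forms of $p$-power degrees.
\end{thm}

\subsection{Moving zero-cycles along curves}

\begin{lemma}\label{lem:curves}
Let $\eta\subseteq U_{\sm}$ and $F\subseteq U$ be disjoint finite sets, and let $G\subsetneq U$ be closed. Then the zero set in $U$ of $N-1$ general forms of large degree vanishing on $\Delta\cup\eta$ is a curve $C$ with $C\cap F=\emptyset$ and $C\not\subseteq G$. The intersection is transversal along $C\cap U_{\sm}$.
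\end{lemma}

\begin{proof}
In large degree these forms generate the ideal sheaf of $\eta$ on $U$ and define an immersion of $U\setminus\eta$. Bertini's theorems give everything except affineness. If $C$ were complete, the zero set in $Y$ would be $C\sqcup\Delta$, contradicting (F1). An integral curve that is not complete is affine.
\end{proof}

For $\dd=(d_1,\dots,d_N)\in\Z^N$, put
\[
\mathcal F_\dd:=H^{d_1}\oplus\dots\oplus H^{d_{N-2}}\oplus H^{d_{N-1}+d_N}.
\]
We write $\Fitt$ for the zeroth Fitting ideal of a module. It annihilates the module, commutes with base change, and can only grow on passing to a quotient module.

\begin{definition}
Fix $\dd$. A \textbf{frame} on a curve $C$ with ideal sheaf $\mathcal K$ is a homomorphism $g\colon\mathcal F_\dd^\vee|_C\to\mathcal K/\mathcal K^2$. A \textbf{null set} on $C$ is a finite reduced subscheme of $C^\circ$ that is the zero scheme of a function $\psi\in\O(C)$ with $1-\psi\in\Fitt(\operatorname{coker}g)$ for some frame $g$. Let $\Null_\dd\subseteq Z_0(U_{\sm})$ be the subgroup generated by all null sets.
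\end{definition}

For a rational function $\phi$ on $C$ and a non-zero ideal $\mathfrak b\subseteq\O(C)$, we write $\phi\equiv1\bmod\mathfrak b$ if $\phi-1\in\mathfrak b\O_{C,P}$ for all $P\in V(\mathfrak b)$.

\begin{lemma}\label{lem:null}
Every curve $C$ has an ideal $\mathfrak c\subseteq\O(C)$ with zero set $C\setminus C^\circ$ such that the following hold for every $\dd$.
\begin{enumerate}
\item Every finite $\eta\subseteq C^\circ$ lies in a null set $\eta\sqcup\eta'$ on $C$, where $\eta'$ can be chosen to avoid any given finite set.
\item If $\phi\in k(C)^*$ and $\phi\equiv1\bmod\mathfrak c$, then $\dv_C\phi\in\Null_\dd$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $\mathcal K/\mathcal K^2$ has generic rank $N-1$. At each $P\in C\setminus C^\circ$, choose $N-1$ elements of its stalk generating a submodule $M_P$ of finite colength. Let $\mathfrak c_P$ be $\mathfrak m_P$ times the Fitting ideal of the quotient by $M_P$. This defines $\mathfrak c$.

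By Nakayama's lemma, changing the chosen elements modulo a high power of $\mathfrak m_P$ does not change $M_P$. As $C$ is affine, there is thus a frame $g$ that has image $M_P$ at each such $P$ and is surjective along $\eta$. Then $\Fitt(\operatorname{coker}g)$ contains an ideal $\mathfrak b=\mathfrak c\mathfrak a$ with $V(\mathfrak a)\subseteq C^\circ\setminus\eta$ finite.

By the Chinese remainder theorem, there is $\psi\in1+\mathfrak b$ with simple zeros at any prescribed finite set disjoint from $V(\mathfrak b)$, and with no zeros at finitely many further prescribed points. Add to $\psi$ a general element of $\mathfrak b$ vanishing doubly at all the prescribed points. Such elements embed the rest of $C\setminus V(\mathfrak b)$, so by Bertini all zeros of $\psi$ become simple. This proves (1).

For (2), suppose first that $\phi\equiv1\bmod\mathfrak b$. After multiplication by functions $\psi$ as above, $\phi$ is regular. For each zero of $\phi$, counted with multiplicity, divide by such a $\psi$ vanishing there, and choose the residual sets of zeros pairwise disjoint. The reciprocal of the result lies in $1+\mathfrak b$ and has only simple zeros. Hence $\dv_C\phi\in\Null_\dd$.

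In general, take a second frame as above that is surjective along $V(\mathfrak a)$. It yields an ideal $\mathfrak c\mathfrak a'$ with $\mathfrak a+\mathfrak a'=(1)$. By weak approximation, any $\phi\equiv1\bmod\mathfrak c$ factors as $\phi_1\phi_2$ with $\phi_1\equiv1\bmod\mathfrak c\mathfrak a$ and $\phi_2\equiv1\bmod\mathfrak c\mathfrak a'$. The previous paragraph applies to both factors.
\end{proof}

A \textbf{move} replaces a finite set $\zeta\subseteq U_{\sm}$ by $\zeta\cup\rho$, or conversely, where $\rho$ is a null set on a curve disjoint from $\zeta$. We write $\sim$ for the equivalence relation generated by moves. The following lemma adapts a standard argument from the theory of Euler class groups, cf.\ \cite[\S4]{BS00}.

\begin{lemma}\label{lem:moves}
If a finite set $\zeta\subseteq U_{\sm}$ lies in $\Null_\dd$, then $\zeta\sim\emptyset$.
\end{lemma}

\begin{proof}
Let $\zeta$ and $F$ be any disjoint finite subsets of $U_{\sm}$, and let $G\subsetneq U$ be closed. By Lemmas~\ref{lem:curves} and~\ref{lem:null}, there is a null set $\zeta\sqcup\eta$ on a curve $C$ missing $F$. There is also a null set $\eta\sqcup\zeta^*$ on a curve missing $F\cup\zeta$, with $\zeta^*\cap(G\cup C)=\emptyset$. For every $F'\subseteq F$ we obtain moves
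\begin{equation}\label{eq:park}
F'\cup\zeta\ \sim\ F'\cup\zeta\cup\eta\cup\zeta^*\ \sim\ F'\cup\zeta^* .
\end{equation}
In particular, every class has a representative avoiding $G$.

Suppose that $\zeta_1\sim\zeta_2$ and that both are disjoint from $\zeta$. Take $F=\zeta_1\cup\zeta_2$, and let $G$ contain all curves and sets in a chain of moves from $\zeta_1$ to $\zeta_2$. Then \eqref{eq:park} gives
\[
\zeta_1\cup\zeta\sim\zeta_1\cup\zeta^*\sim\zeta_2\cup\zeta^*\sim\zeta_2\cup\zeta .
\]
It follows that the union of disjoint representatives depends only on their classes. Indeed, to compare $\zeta_1\cup\xi_1$ with $\zeta_2\cup\xi_2$, replace both $\xi_1$ and $\xi_2$ by one equivalent set disjoint from $\zeta_1\cup\zeta_2$.

The classes thus form a commutative monoid. It is a group, because $\zeta\cup\eta\sim\emptyset$. The homomorphism from $Z_0(U_{\sm})$ that sends each point to its class sends each finite set to its class, and it kills $\Null_\dd$.
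\end{proof}

The next lemma, which depends on the ground field, places a whole chain of moves inside one affine chart.

\begin{lemma}\label{lem:chart}
For every finite union $\Gamma$ of curves, there is a form $s$ that vanishes on $\Delta$ and nowhere on $\Gamma$.
\end{lemma}

\begin{proof}
Every component of the closure $\overline\Gamma\subseteq Y$ meets $\Delta$. At a point of $\overline\Gamma\cap\Delta$, elements of the conductor realize any sufficiently large orders of vanishing along the branches. Hence, for $d$ large and divisible, there is an effective Cartier divisor on $\overline\Gamma$ with support $\overline\Gamma\cap\Delta$ and with the same degree as $\O(d)$ on every component. By (F3), some power of $\O(d)|_{\overline\Gamma}$ has a section with zero set $\overline\Gamma\cap\Delta$. A power of this section vanishes on the scheme $\overline\Gamma\cap\Delta$, so it glues with the zero section on $\Delta$. A further power lifts to $Q$ by Serre vanishing.
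\end{proof}

\subsection{Control at infinity}

In this subsection and in Proposition~\ref{prop:move}, fix a non-zero form $s$ vanishing on $\Delta$, of degree $m$ \emph{prime to $p$}. Let $U_s=\{s\neq0\}=\Spec B$. We trivialize $H^m$ on $U_s$ by $s$ and put $B_d:=H^0(U_s,H^d)$ for $d\in\Z/m$. An element of $B_d$ is represented by forms of all large degrees congruent to $d$.

Let $d_1,\dots,d_N$ be powers of $p$. A \textbf{row} of degree $\dd$ is an element $a\in\bigoplus_iB_{d_i}$. We say that it generates the ideal $(a)\subseteq B$ of its zero scheme. An \textbf{elementary operation} replaces $a_i$ by $a_i+wa_j$, where $i\neq j$ and $w\in B_{d_i-d_j}$. It does not change $(a)$.

\begin{definition}
A row $a$ is \textbf{admissible} if $a_1,\dots,a_{N-1}$ are represented by forms $\alpha_1,\dots,\alpha_{N-1}$ of $p$-power degrees with $V(\alpha_1,\dots,\alpha_{N-1},s)=\Delta$.

Let $\alpha$ be a form of $p$-power degree vanishing on $\Delta$. An element of $B_d$ is \textbf{$\alpha$-monic of order $r\geq1$} if it is represented by a form $\alpha^r+s\beta$ of degree $r\deg\alpha$.
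\end{definition}

Products of $\alpha$-monic elements are $\alpha$-monic, and their orders add. Adding a fixed element to an $\alpha$-monic one of sufficiently large order gives an $\alpha$-monic element of the same order. A row stays admissible if an entry $a_i$ with $i<N$ is replaced by an $\alpha_i$-monic element of $p$-power order. No condition is imposed on the last entry, and this freedom drives the argument.

\begin{lemma}\label{lem:monic}
Let $W\subseteq U_s$ be a subscheme that is closed in $U$, and let $w\in B_d$. For all large $r$ with $r\deg\alpha\equiv d\bmod m$, there is an $\alpha$-monic element of order $r$ that agrees with $w$ on $W$.
\end{lemma}

\begin{proof}
We have $\overline W\cap V(s)\subseteq\Delta\subseteq V(\alpha)$. By the Nullstellensatz, some form $\alpha^{r_0}+s\beta$ vanishes on the scheme $W$. Multiply it by $\alpha^{r-r_0}$ and add a representative of $w$ divisible by $s$.
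\end{proof}

Such orders $r$ exist for every $d$, since $\deg\alpha$ is prime to $m$.

\begin{lemma}\label{lem:flex}
Let $a$ be admissible and let $W\subseteq U_s$ be a subscheme closed in $U$. Every product of elementary operations over $W$ is the restriction of a product of elementary operations over $U_s$ that takes $a$ to an admissible row.
\end{lemma}

\begin{proof}
Coefficients extend from $W$ to the affine scheme $U_s$, and operations that change $a_N$ preserve admissibility. An operation between two of the first $N-1$ entries is a commutator of operations involving $a_N$. So it suffices to treat $a_i\mapsto a_i+wa_N$.

First replace $a_N$ by $a_N'=a_N+w_1a_i$, where $w_1$ vanishes on $W$ and is $\alpha_i$-monic of large order. Then $a_N'$ is $\alpha_i$-monic. Next replace $a_i$ by $a_i+w_2a_N'$, where $w_2$ agrees with $w$ on $W$ and is $\alpha_i$-monic of large order. The new entry is $\alpha_i$-monic. By Lemma~\ref{lem:monic}, its order can be any large integer congruent to $1$ modulo $m$, so it can be a power of $p$.
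\end{proof}

Two sets of zeros cancel only if their local generators have compatible determinants. Frobenius allows us to adjust these determinants.

\begin{lemma}\label{lem:orient}
Let $a$ be an admissible row of degree $\dd$ with finitely many zeros. Put $I=(a)$ and $W=V((I^{[p]})^2)$, and let $c\in\O(W)^*$. Then $I^{[p]}$ is generated by an admissible row of degree $p\dd$ that restricts to $(a_1^p,\dots,a_{N-1}^p,c\,a_N^p)$ on $W$.
\end{lemma}

\begin{proof}
By Hensel's lemma, there is $\lambda\in\O(W)^*$ with $\lambda^{1-p}=c$. The bundle $H$ is trivial on the finite scheme $W$, so $\operatorname{diag}(\lambda,1,\dots,1,\lambda^{-1})$ is a product of elementary operations there. Apply it by means of Lemma~\ref{lem:flex}, and raise the last entry to the $p$-th power. Then apply $\operatorname{diag}(\lambda^{-1},1,\dots,1,\lambda)$ in the same way, and raise the other entries to the $p$-th power. Each step preserves admissibility and the set of zeros. The resulting row has the stated restriction to $W$, so it generates $I^{[p]}$ by Nakayama's lemma.
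\end{proof}

\subsection{Cancelling zeros}

We now realize moves by admissible rows. A \textbf{move datum} of degree $\dd$ is a triple $(K,g,\psi)$ with the following properties. The ideal $K\subseteq B$ defines a one-dimensional subscheme that is closed in $U$. The $(N-1)$-tuple $g$ lies in $K\cdot H^0(U_s,\mathcal F_\dd)$. The function $\psi\in B$ satisfies
\begin{equation}\label{eq:fitt}
1-\psi\in K+\Fitt(K/(g)),
\end{equation}
and $K+(\psi)$ defines a finite subscheme of $U_{\sm}$.

The right side of \eqref{eq:fitt} depends only on the $B/K$-module $K/(K^2+(g))$. Hence a null set on a curve in $U_s$ gives a move datum, by lifting its frame and its function to $U_s$. If $(K,g,\psi)$ is a move datum, then $(K^{[q]},g^q,\psi^q)$ is one of degree $q\dd$, because $K^{[q]}/(g^q)$ is a quotient of the Frobenius pullback of $K/(g)$.

\begin{prop}\label{prop:move}
Let $(K,g,\psi)$ be a move datum of degree $\dd$. Put $W=V(K)$ and $J=K+(\psi)$, and let $I\subseteq B$ define a finite subscheme disjoint from $W$.
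\begin{enumerate}
\item If $I$ is generated by an admissible row of degree $\dd$, then so is $I\cap J$.
\item If $I\cap J$ is generated by an admissible row of degree $\dd$, then $I^{[p]}$ is generated by an admissible row of degree $p\dd$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a$ be the given row. At a point of $V(J)$, condition \eqref{eq:fitt} gives $K=(g)$. There, $(g,\psi)$ is a system of parameters in a regular local ring. It is thus a regular sequence and a basis of $J/J^2$.

In case (2), $a$ is another such basis. The determinant of the transition matrix is a well-defined unit on $V(J)$, since $\det\mathcal F_\dd=H^{d_1+\dots+d_N}$. Apply Lemma~\ref{lem:orient}, and replace $I$ and the move datum by their $p$-th Frobenius powers. We may then assume that this determinant is $1$, and we have to generate $I$ itself. Elementary operations do not change the determinant.

Put $(\psi_0,\psi_1)=(1,\psi)$ in case (1) and $(\psi_0,\psi_1)=(\psi,1)$ in case (2). In both cases $(a)=I\cap(K+(\psi_0))$, and we seek an admissible row generating $I\cap(K+(\psi_1))$.

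\emph{Step 1: reduction to two entries.} On $W$ we have $a=\psi_0e$ for a row $e$ without zeros, because $\psi_0$ is a non-zero-divisor on $W$. By elementary operations over $W$, make the last entry of $e$ non-zero at one point of each component of $W$. It then has finitely many zeros, and at these we make the second last entry non-zero. These two entries now have no common zero, so we can use them to clear the others. By Lemma~\ref{lem:flex} we may therefore assume that
\[
a=(a_1,\dots,a_{N-2},x,y)\equiv\psi_0\,(0,\dots,0,e_1,e_2)\mod K,
\]
where $e_1,e_2,\xi_1,\xi_2$ are sections on $U_s$ with $\xi_1e_1+\xi_2e_2\equiv1\bmod K$. Put
\[
h:=e_2x-e_1y,\qquad z:=\xi_1x+\xi_2y,\qquad g':=(a_1,\dots,a_{N-2},h).
\]
Then $z\equiv\psi_0\bmod K$ and $g'\in K\cdot H^0(U_s,\mathcal F_\dd)$.

\emph{Step 2: arranging $g'\equiv g\bmod K^2$.} We first arrange this congruence modulo $K^2+zK$. In case (1) there is nothing to do. In case (2) we have $K^2+zK=JK$. Along $V(J)$, write $g'\equiv\tau g\bmod JK$, with $\tau$ an endomorphism of $\mathcal F_\dd|_{V(J)}$. The passage from $a$ to $(g',z)$ has determinant $\xi_1e_1+\xi_2e_2\equiv1$. The passage from $(g,\psi)$ to $(g',z)$ is block triangular with determinant $\det\tau$. Hence $\det\tau=1$. Over the finite scheme $V(J)$, the matrix $\tau$ is then a product of elementary ones, so it lifts to an automorphism of $\mathcal F_\dd|_{U_s}$. Applying this automorphism to $g$ does not change the ideal $(g)$, and it gives $g'\equiv g\bmod JK$.

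In both cases we now have $g\equiv g'+z\kappa\bmod K^2$ for a tuple $\kappa$ vanishing on $W$. Apply Lemma~\ref{lem:flex} on $V(K^2)$ to the operations $a_i\mapsto a_i+\kappa_i(\xi_1x+\xi_2y)$ for $i\leq N-2$. Also replace $(e_1,e_2)$ by $(e_1-\kappa_{N-1}\xi_2,\ e_2+\kappa_{N-1}\xi_1)$, which adds $\kappa_{N-1}z$ to $h$. This gives $g'\equiv g\bmod K^2$ and preserves the congruences of Step~1.

\emph{Step 3: the new row.} Let $\alpha_1,\dots,\alpha_{N-1}$ witness the admissibility of $a$, and put $\alpha=\alpha_{N-1}$, which represents $x$. By Lemma~\ref{lem:monic}, we can change $e_1$ and then $e_2$ modulo $K^2$ so that both are $\alpha$-monic, the order of $e_2$ being so large that $h$ is $\alpha$-monic too. The subscheme $D:=V(g')\subseteq U_s$ is then closed in $U$, because its closure meets $V(s)$ inside $V(\alpha_1,\dots,\alpha_{N-1},s)=\Delta$.

By Step~2, condition \eqref{eq:fitt} holds with $g'$ in place of $g$. So there is $u\in B$ with
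\[
u\equiv\psi_1-\psi_0\mod K\qquad\text{and}\qquad uK\subseteq(g').
\]
Both properties depend only on $u|_D$. By Lemma~\ref{lem:monic} applied to $D$, we may take $u$ to be $\alpha$-monic of any large order divisible by $m$. The order of $e_1$ is congruent to $1$ modulo $m$, so we can make $x+ue_1$ an $\alpha$-monic element of $p$-power order. The row
\[
a':=(a_1,\dots,a_{N-2},\ x+ue_1,\ y+ue_2)
\]
is then admissible.

Since $e_2(x+ue_1)-e_1(y+ue_2)=h$, both $(a)$ and $(a')$ contain $(g')$. We compute $(a')$ locally. Away from $W$ we have $u\in(g')$, and so $(a')=(a)=I$. Modulo $K$ we have $a'\equiv\psi_1(0,\dots,0,e_1,e_2)$, so $a'$ has no zero on $W\setminus V(J)$. At a point of $V(J)$ the function $u$ is a unit, so $K=(g')$ and $(a')=K+(\psi_1)$. Therefore $(a')=I\cap(K+(\psi_1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equations}]
Let $U'$ be the dense open set in the hypothesis. By Lemma~\ref{lem:curves}, general forms $\alpha_1,\dots,\alpha_{N-1}$ of large degree $q_0$ vanishing on $\Delta$ cut out a curve $C$ meeting $U'$. A general form $\beta$ of degree $q_0$ cuts out on $C$ a cycle $\zeta_0$ supported in $U'$, so $\zeta_0\in\Rat(U)$.

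If $\phi$ is as in the definition of $\Rat(U)$, then $\phi^q-1=(\phi-1)^q$, so $\phi^q\equiv1$ modulo the ideal $\mathfrak c$ of its curve for large $q$. By Lemma~\ref{lem:null}, for all large $q$ the cycle $q\zeta_0$ lies in $\Null_\dd$ for every $\dd$. Fix such a $q$, large enough that the forms of degree $qq_0$ vanishing on the scheme $V(\mathfrak c)\subseteq C$ embed $C^\circ$. Let $\alpha_N$ be the sum of $\beta^q$ and a general such form. By Bertini, the zero scheme of $\alpha_1,\dots,\alpha_N$ in $U$ is a reduced finite set $\zeta\subseteq C^\circ$. Since $\alpha_N/\beta^q\equiv1\bmod\mathfrak c$, we obtain
\[
\zeta=q\zeta_0+\dv_C(\alpha_N/\beta^q)\in\Null_\dd\qquad\text{for }\dd=(q_0,\dots,q_0,qq_0).
\]

By Lemma~\ref{lem:moves}, there is a chain of moves from $\zeta$ to $\emptyset$. By Lemma~\ref{lem:chart}, there is a form $s$ vanishing on $\Delta$ with no zero on $C$ or on any curve of this chain. In particular, $V(\alpha_1,\dots,\alpha_{N-1},s)=\Delta$.

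Write $\deg s=q_1m$ with $m$ prime to $p$. Replace $Q$ by its $q_1$-th Veronese subring, with degrees divided by $q_1$. This replaces $H$ by $H^{q_1}$ and gives $s$ the degree $m$. The row $(\alpha_1^{q_1},\dots,\alpha_N^{q_1})$ is admissible of degree $\dd$, and it generates $I_\zeta^{[q_1]}$, where $I_\zeta\subseteq B$ is the ideal of $\zeta$. For each move of the chain, lift the frame and the function to $U_s$. Their $q_1q'$-th Frobenius powers, together with that of the ideal of the curve, form a move datum of degree $q'\dd$ for every $q'$.

Now apply Proposition~\ref{prop:move} along the chain. For each set $\zeta'$ in it, we find some $q'$ and an admissible row of degree $q'\dd$ generating $I_{\zeta'}^{[q_1q']}$. At the end we have an admissible row $a$ without zeros on $U_s$. Let $\alpha'_1,\dots,\alpha'_{N-1}$ witness its admissibility.

Replace $a_N$ by $a_N+wa_1$, with $w$ an $\alpha'_1$-monic element of large order. The new entry is $\alpha_1'$-monic, and its order can be any large $r$ with $r\deg\alpha'_1\equiv q'd_N\bmod m$. We can take $r$ to be a power of $p$. Then $a_N$ is represented by a form $\alpha'_N$ of $p$-power degree that vanishes on $\Delta$. The forms $\alpha'_1,\dots,\alpha'_N$ have no common zero on $U_s$, and their zero set in $V(s)$ is $\Delta$.
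\end{proof}

\subsection{The symmetric square}\label{ssec:sym}

We return to the notation of Section~\ref{sec:diag}. Fix $0\neq f_0\in R_1$ and let $X_0:=X\setminus V(f_0)$. The hypersurface $V(\delta f_0)\subseteq\Proj(R\otimes R)$ has pure dimension $2n$. It is the union of an open set $X_0\times X_0$ and of the locus $f_0(v)=f_0(w)=0$, which has dimension $2n-1$. It is therefore irreducible, and
\[
Q:=S/\sqrt{(\delta f_0)}
\]
is a domain. Let $Y=\Proj Q$, let $\Delta=V(\delta R_1)\subseteq Y$, and let $U=Y\setminus\Delta$. The quotient by the exchange of factors is étale wherever this involution acts freely. So the unordered pairs $\{u,v\}$ of distinct smooth points of $X_0$ form a dense open subset of $U_{\sm}$.

The next proposition shows that the obstruction of Example~\ref{ex:uncountable} disappears over $\Fp$. It uses a familiar device from the study of zero-cycles over this field: a bilinear map on a divisible torsion group is zero.

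\begin{prop}\label{prop:vanish}
For distinct smooth points $u_0,v_0\in X_0$, the point $\{u_0,v_0\}$ lies in $\Rat(U)$.
\end{prop}

\begin{proof}
By Bertini, there is a one-dimensional closed subvariety $E\subseteq X_0$ that contains $u_0$ and $v_0$ and is smooth at both. Put $E^\circ:=E_{\sm}\cap X_{\sm}$. Let $\overline E$ be the smooth projective model of $E$, and let $\mathfrak m:=\overline E\setminus E^\circ$. Let $P$ be the group of divisors on $E^\circ$ modulo divisors of functions equal to $1$ on $\mathfrak m$. Its degree zero part $P^0$ is the group of points of the generalized Jacobian with reduced modulus $\mathfrak m$, which is a semiabelian variety \cite[Chapter~V]{Ser88}. So $P^0$ is divisible, and it is torsion by (F3).

Define a symmetric bilinear map $b$ on divisors of $E^\circ$, with values in $Z_0(U_{\sm})/\Rat(U)$, by
\[
b(u,v):=\{u,v\}\quad\text{for }u\neq v,\qquad b(u,u):=0 .
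\]
Fix $u\in E^\circ$, and let $C_u$ be the closure in $U$ of the image of $v\mapsto\{u,v\}$. Its closure in $Y$ meets $\Delta$ at $v=u$, so $C_u$ is affine. The map $v\mapsto\{u,v\}$ is a closed immersion of $E\setminus\{u\}$ into the open subset of $U$ formed by the pairs of distinct points of $X_0$. It thus identifies $E^\circ\setminus\{u\}$ with an open subset of $C_u^\circ$, and all other points of the normalization of $C_u$ lie in $\mathfrak m$. For $\phi$ equal to $1$ on $\mathfrak m$, the element $b(u,\dv\phi)$ is therefore the class of $\dv_{C_u}\phi$, which is zero. Hence $b$ descends to $P\times P$.

Since $P^0$ is divisible and torsion, $b(P^0,P^0)=0$. So the homomorphism $\chi:=b(u,\cdot)$ on $P^0$ does not depend on $u$. From $b(u,u)=0$ we get $b(u,v)=\chi(v-u)$, and symmetry gives $2\chi(v-u)=0$. The classes $v-u$ generate $P^0$, so $2\chi=0$. Divisibility forces $\chi=0$, and thus $b(u_0,v_0)=0$.
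\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a projective variety of dimension $n\geq3$ over $\Fp$, and let $L$ be ample. Then $\gamma(X,L^q)\leq2n$ for all large powers $q$ of $p$. If $0\neq f_0\in H^0(X,L)$, the injection can be chosen of the form $[f_0^q:f_1:\dots:f_{2n}]$.
\end{thm}

\begin{proof}
After replacing $L$ and $f_0$ by a $p$-power, we may assume that $L$ embeds $X$ and that $f_0$ is a non-zero linear form. If no $f_0$ is given, choose one. By Proposition~\ref{prop:vanish} and Theorem~\ref{thm:equations}, the set $\Delta\subseteq Y$ is cut out by $2n$ forms of $p$-power degrees. Lift them to forms $a_1,\dots,a_{2n}\in S$. Then $\hat\Delta=V(\delta f_0,a_1,\dots,a_{2n})$. Theorem~\ref{thm:exchange} and Lemma~\ref{lem:cone} complete the proof.
\end{proof}

\begin{cor}\label{cor:exact}
Let $X$ and $L$ be as in Theorem~\ref{thm:main}, and let $m\geq2$ be prime to $p$. Then $\gamma(X,L^{mq})=2n$ for all large $q$. If $X$ has an irreducible finite étale cover of degree at least two, then $\gamma(X)=2n$.
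\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $L^m$ and Proposition~\ref{prop:lower} to $L^q$.
\end{proof}

Recall that a set of invariants is \textbf{separating} if it distinguishes any two points that are distinguished by some invariant.

\begin{cor}\label{cor:affine}
Let $n\geq3$.
\begin{enumerate}
\item Every affine variety of dimension $n$ over $\Fp$ admits a finite injective morphism to $\A^{2n}$. The bound $2n$ is optimal.
\item If a group $G$ acts on an affine variety $V$ over $\Fp$ and $\O(V)^G$ has transcendence degree $n$, then there is a separating set of at most $2n$ invariants.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Apply Theorem~\ref{thm:main} to a projective closure, with $f_0$ the equation of the hyperplane at infinity. The resulting morphism is finite, and the given affine variety is the preimage of $\A^{2n}$. Optimality is Example~\ref{ex:affine}.

(2) The ideal of $\O(V\times V)$ generated by the $\delta f$ with $f\in\O(V)^G$ is generated by finitely many of them. So some finitely generated subalgebra $A\subseteq\O(V)^G$ is separating, and we may enlarge it to have dimension $n$. Now apply (1) to $\Spec A$.
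\end{proof}

\end{document}
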